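\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem*{mthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ep}{\varepsilon}
\newcommand{\keb}{\mathrm{KE}_\beta}
\newcommand{\dbar}{\overline\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Aut}{Aut}
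\DeclareMathOperator{\wt}{wt}

\title[Conic Kähler-Einstein metrics and the normal sequence]{Conic Kähler-Einstein metrics near the critical angle and stability of the normal sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a Fano manifold and let $D$ be a smooth Kähler-Einstein divisor with $-K_X\sim_\Q\alpha D$, $\alpha>1$. Biquard and Guenancia described the Kähler-Einstein metrics with nearly critical cone angle along $D$, assuming that the automorphisms of $D$ extend to $X$. We solve the problem with no assumption on automorphisms. The metrics exist if and only if the extension class of the normal sequence of $D$ has a closed orbit. Whenever they exist, they converge to the normal cone, and a distinguished Tian-Yau metric on $X\setminus D$ bubbles off at an explicit rate. The orbit is always closed if $\alpha<3$ or $\dim X\le3$, but not always in dimension $4$.
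\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Conic Kähler-Einstein metrics and the critical angle}
Let $X$ be a Fano manifold of dimension $n\ge2$, and let $D$ be a smooth divisor with $-K_X\sim_\Q\alpha D$ and $1<\alpha<n+1$. The upper bound only excludes a hyperplane in $\PP^n$. For $\beta\in(0,1)$, a $\keb$ metric is a Kähler metric $\omega$ on $M:=X\setminus D$ which is locally quasi-isometric along $D$ to the flat cone metric of angle $2\pi\beta$, and which satisfies
\[\Ric\omega=\mu\,\omega,\qquad\mu:=\alpha-1+\beta .\]
By the work of Li and Sun \cite{LS}, such a metric can exist only if
\[\beta>\beta_*:=\frac{\alpha-1}n .\]

Suppose that $D$ is Kähler-Einstein. As $\beta$ decreases to $\beta_*$, one expects $X$ to degenerate to the normal cone of $D$, with a complete Ricci flat metric on $M$ as a bubble. This was conjectured in \cite{LS} for a plane conic and proved by Delcroix \cite{Del23} for rank one horosymmetric manifolds. The most general result so far is due to Biquard and Guenancia \cite{BG}, who assume that the restriction map $\Aut^\circ(X,D)\to\Aut^\circ(D)$ is onto; they had treated $\alpha=1$ in \cite{BG22}. They note that they know no smooth pair violating this assumption, which raises the question whether the picture holds for every pair.

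We show that it does not, and we determine exactly the pairs for which it does.

\subsection{Statement of the main theorem}

\subsubsection{Varieties}
Let $L=N_D$, and let $\overline L$ be the projective cone obtained by adding one point to $L$. The normal sequence $0\to T_D\to T_X|_D\to L\to0$ has an extension class
\[\kappa\in H^1(D,T_D\otimes L^{-1}).\]
Let $G$ be the identity component of the group of automorphisms of the polarized manifold $(D,L)$ which respect the isomorphism between powers of $L$ and of $K_D^{-1}$ given by adjunction. It is a finite cover of $\Aut^\circ(D)$, and it acts linearly on $H^1(D,T_D\otimes L^{-1})$.

As in \cite{BG}, let $j_0\in\mathbb N_{>0}\cup\{\infty\}$ be the supremum of the integers $j$ for which the schemes $(D,\cO_X/\mathcal I_D^j)$ and $(D,\cO_L/\mathcal I_D^j)$ are isomorphic. Thus $j_0=1$ if and only if $\kappa\ne0$.

\subsubsection{Metrics}
We write $dd^c=i\partial\dbar$. Let $\cH$ be the space of hermitian metrics $h$ on $L$ with Kähler-Einstein curvature, normalized as in section~\ref{sec setup}. Each $h\in\cH$ determines
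\begin{itemize}
\item a Ricci flat cone metric $dd^c\varrho$ on $L\setminus D$, where $\varrho(\zeta)=|\zeta|_h^{-2\beta_*}$;
\item a $\mathrm{KE}_{\beta_*}$ metric $\omega_*=\beta_*^{-1}dd^c\log(1+\varrho)$ on $\overline L$, whose isometry class is independent of $h$;
\item a Tian-Yau metric $\omega_h=dd^c\Phi_h$ on $M$ asymptotic to $dd^c\varrho$ \cite{TY}, with a canonical potential $\Phi_h>0$, see section~\ref{sec TY};
\item the $L^2$ norm $\|\kappa\|_h$ of the harmonic representative of $\kappa$.
\end{itemize}

\subsubsection{Results}
Set
\[\ep_\beta=\begin{cases}(\beta-\beta_*)^{\frac{\alpha-1}{nj_0}}&\text{if }j_0<\alpha-1,\\[2pt]
\Big(\frac{\beta-\beta_*}{-\log(\beta-\beta_*)}\Big)^{\frac1n}&\text{if }j_0=\alpha-1,\\[2pt]
(\beta-\beta_*)^{\frac1n}&\text{if }j_0>\alpha-1.\end{cases}\]

\begin{mthm}
Let $X$ be a Fano manifold of dimension $n\ge2$, and let $D$ be a smooth Kähler-Einstein divisor with $-K_X\sim_\Q\alpha D$, $1<\alpha<n+1$. The following are equivalent.
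\begin{enumerate}[label=\rm(\alph*)]
\item There is a $\keb$ metric for some $\beta\in(0,1)$.
\item There is a $\keb$ metric for every $\beta>\beta_*$ close enough to $\beta_*$.
\item The orbit $G\cdot\kappa$ is closed in $H^1(D,T_D\otimes L^{-1})$.
\end{enumerate}
If they hold, then $h\mapsto\|\kappa\|_h$ has a minimizer $h_0\in\cH$, unique up to $\Aut^\circ(X,D)$. Moreover there are a constant $u_0>0$ and $\keb$ metrics $\omega_\beta$ such that, as $\beta\to\beta_*$:
\begin{enumerate}[label=\rm\arabic*.]
\item $\omega_\beta=(1+o(1))\,\beta^{-1}dd^c\log\big(1+(u_0\ep_\beta\Phi_{h_0})^{\beta/\beta_*}\big)$ as hermitian forms, uniformly on $X\setminus D$;
\item $(X,\omega_\beta)\to(\overline L,\omega_*)$ in the Gromov-Hausdorff topology;
\item $\ep_\beta^{-1}\omega_\beta\to\frac{u_0}{\beta_*}\,\omega_{h_0}$ in $C^\infty_{\rm loc}(X\setminus D)$.
\end{enumerate}
\end{mthm}

In most cases there is no condition to check.

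\begin{cor}\label{cor auto}
Suppose in addition that $n\le3$, or $\alpha<3$, or $\alpha\notin\mathbb Z$, or $L$ is divisible in $\mathrm{Pic}(D)$, or the normal sequence splits. Then $G$ fixes $\kappa$, the map $\Aut^\circ(X,D)\to\Aut^\circ(D)$ is onto, and all the conclusions of the Main Theorem hold.
\end{cor}

The first order invariant $\kappa$ decides everything because of the following vanishing theorem.

\begin{thm}\label{thm van}
Let $Y$ be a Fano manifold of dimension $m\ge2$ with a nontrivial $\C^*$ action. Write $-K_Y=rH$, with $H$ a line bundle and $r$ a positive integer. Let $j\ge2$, $j\ne r$. Then $H^1(Y,T_Y\otimes H^{-j})=0$, unless $Y$ is a quadric, $H=\cO(1)$ and $j=2$.
\end{thm}

\begin{rem}\leavevmode
\begin{enumerate}
\item Both alternatives occur for the quintic del Pezzo fourfold $X$, see section~\ref{sec ex}. Its smooth hyperplane sections are all isomorphic to one Kähler-Einstein threefold, and the restriction map is never onto. For a general section the orbit of $\kappa$ is closed. For a special one it is not, and no $\keb$ metric exists for any $\beta$.
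\item The $\keb$ metric is unique up to $\Aut^\circ(X,D)$ \cite{Bern}. So the theorem describes all $\keb$ metrics with $\beta$ near $\beta_*$, and it selects a Tian-Yau metric even when $\Aut^\circ(X,D)$ is not transitive on $\cH$.
\end{enumerate}
\end{rem}

The pair $(X,(1-\beta_*)D)$ is known to be K-semistable, see \cite{LS,LZ,ZZ}, and \cite{CDG} for a recent application. That nearby polystability should be a finite dimensional GIT problem is a familiar principle in deformation theory \cite{Sze} and in wall crossing \cite{ADL}. Bubbles are related to deformations of negative weight in \cite{Li,Oda}. Here we reduce the GIT problem to the single class $\kappa$, and we identify the bubble and its scale.

\subsection{Strategy of proof}

\subsubsection{The algebraic part}
Theorem~\ref{thm van} is proved by comparing weights on the Bia\l ynicki-Birula cells. It implies that $G$ acts trivially on the deformations of the affine cone over $D$ of weight at most $-2$. Hence the symmetries of $\kappa$ extend to $X$, and a degeneration of $\kappa$ extends to a degeneration of $(X,D)$ with zero Futaki invariant. This gives (a)$\Rightarrow$(c).

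\subsubsection{The analytic part}
We use the global approximate potentials $\beta^{-1}\log(1+(\ep\Phi_h)^{\beta/\beta_*})$. Their error is an explicit function of $\Phi_h$ and $\Phi_h-|\partial\Phi_h|^2$. The parameters $(h,\ep)$ account for all the obstructions, so the equation reduces to finding a critical point of the Ding functional in these parameters. When $G$ moves $\kappa$, its leading part is
\[c\,\|\kappa\|_h^2\,\ep^{1/\beta_*}-c'(\beta-\beta_*)\log\ep,\qquad c,c'>0,\]
which has a minimum exactly when $G\cdot\kappa$ is closed.

\subsection{Comparison with \cite{BG}}
The three rates $\ep_\beta$, the balance between cone angle and scale, and the use of a Bochner formula for the Tian-Yau potential all come from \cite{BG}. Our linear analysis follows theirs in outline. We need neither the Calabi Ansatz for $\beta>\beta_*$ nor a formal perturbation of the Tian-Yau metric, and we do not use their main theorem.

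Since (c) is necessary, our theorem covers every pair for which the conclusion of \cite{BG} holds. Under their hypothesis $G$ acts on the line $\C\kappa$ by a character, and (c) says that this action is trivial. This is automatic if $G$ is semisimple. In general it would follow from their theorem and our implication (a)$\Rightarrow$(c). We have no independent proof of it, and the potentials of central vector fields do not seem to be eliminated by the equivariant argument of \cite[\S7.4]{BG}. We know no pair where the character is nontrivial.

\section{Geometric setup}\label{sec setup}

From now on $b:=\beta_*\in(0,1)$, $\mu_*:=(n+1)b$, and $s$ is the canonical section of $\cO_X(D)$. A trivialization of a multiple of $K_X+\alpha D$ gives a volume form $dV$ on $M$. Its leading term along $D$ is a $G$-invariant volume form $dV_L$ on $L\setminus D$. We normalize $h\in\cH$ by $(dd^c\varrho)^n=dV_L$. If $\Theta_h$ is the curvature of $h$, then $b\Theta_h$ has Einstein constant $n$. We write $\Box=\dbar^*\dbar$ for this metric, acting on sections of powers of $L$.

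By the theorems of Matsushima and Bando-Mabuchi, $G$ is reductive and acts transitively on $\cH$ with maximal compact stabilizers. The nonzero eigenvalues of $\Box$ on functions are at least $n$, and the variation of $\log\varrho$ identifies $T_h\cH$ with the real functions $\theta$ on $D$ such that $\Box\theta=n\theta$.

We have $\|\kappa\|_{g^*h}=\|g\cdot\kappa\|_h$. The Kempf-Ness theorem \cite{KN} therefore gives the following.

\begin{lem}\label{lem KN}
If $G\cdot\kappa$ is closed, then the stabilizer $G_\kappa$ is reductive, and the minimizers of $h\mapsto\|\kappa\|_h$ form a single closed $G_\kappa^\circ$-orbit in $\cH$.
\end{lem}

If $n=2$, the pair is $\PP^2$ with a conic or $\PP^1\times\PP^1$ with the diagonal. Then $G$ is semisimple and its action extends to $X$, so it fixes $\kappa$ and $dV$.

All Laplacians are traces of $dd^c$. Let $\Delta_C$ be that of $dd^c\varrho$, and let $\xi_C=\nabla^{1,0}\varrho=-b^{-1}\zeta\partial_\zeta$. A function $u$ on $L\setminus D$ has \emph{bidegree} $(k,l)$ if $\xi_Cu=ku$ and $\bar\xi_Cu=lu$. Then $\varrho^{-l}u$ is a smooth section of $L^{b(k-l)}$ over $D$, on which $\Box$ acts. From $\Delta_C\varrho=n$ and $|\partial\varrho|^2=\varrho$ we get
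\begin{equation}\label{cone lap}
\varrho\,\Delta_Cu=\big(l(k+n-1)-\Box\big)u .
\end{equation}

\section{A vanishing theorem}\label{sec van}

We prove Theorem~\ref{thm van}; the notation of this section is local to it. For similar uses of weights on polarized manifolds, see \cite{ORSW}.

If $m=2$, then $Y$ is toric, and $H^1(T_Y\otimes H^{-j})=H^1(\Omega^1_Y\otimes H^{r-j})$ is zero by Bott vanishing and Serre duality. So assume $m\ge3$.

Let $\mathcal A$ be the bundle of dilation invariant vector fields on the $\C^*$-bundle associated with $H$, and let $E=\mathcal A\otimes H^{-j}$. The sequence
\[0\to H^{-j}\to E\to T_Y\otimes H^{-j}\to0\]
and Kodaira vanishing give $H^1(E)=H^1(T_Y\otimes H^{-j})$. The $\C^*$-bundle has a nowhere vanishing algebraic volume form, unique up to a constant. Hence there is a divergence operator $\mathrm{div}:E\to H^{-j}$, which commutes with automorphisms.

\subsection{Weights}
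We recall some facts from \cite{BB}. For a fixed component $F$, the cell $S_F=\{y:\lim_{t\to0}t\cdot y\in F\}$ is, locally over $F$, a product with a vector space. The weights of that space are the positive tangent weights at $F$. Exactly one component, the source $F_0$, has no negative tangent weight, and its cell $U$ is open. Exactly one, the sink $F_\infty$, has no positive tangent weight.

Functions on a cell have nonpositive weights. So if $\mathcal V$ is a linearized bundle whose weights along $F$ are at most $\chi$, then
\begin{equation}\label{cell}
H^q(S_F,\mathcal V)_\chi=H^q\big(F,(\mathcal V|_F)_\chi\big).
\end{equation}
If an orbit with stabilizer of order $t$ goes from $F$ to $F'$, a linearized line bundle on its normalized closure satisfies
\begin{equation}\label{degree}
\wt_F-\wt_{F'}=t\cdot\deg .
\end{equation}

Linearize $H$ so that its weight $w(F)$ vanishes at the sink, and put $W=w(F_0)>0$. By \eqref{degree}, $0<w(F)<W$ for all other components, and the tangent weights at $F$ lie in $[w(F)-W,\,w(F)]$. An orbit leaving $F$ with tangent weight $w(F)>0$ has $H$-degree one and ends in the sink.

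Suppose that $c\in H^1(E)$ is a nonzero class of weight $\chi$. Reversing the action changes $w$ to $W-w$ and $\chi$ to $-jW-\chi$. So we may assume
\begin{equation}\label{chi}
\chi\ge-\tfrac j2W\ge(1-j)W .
\end{equation}

\subsection{The key lemma}

\begin{lem}\label{lem key}
Under \eqref{chi}, we have $j=2$ and $\chi=-W$, and one of the following holds.
\begin{enumerate}[label=\rm(\Alph*)]
\item The multiplicity $e$ of the tangent weight $W$ at $F_0$ is at least $\max(1,\dim F_0)$.
\item $F_0$ is a point. Among the other components, $w$ is maximal at some $F\ne F_\infty$ which has $w(F)$ as a tangent weight and has exactly one negative tangent weight.
\item $F_\infty$ is a divisor and $F_0$ is not.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1. The case $c|_U\ne0$.}
The weights of $E|_{F_0}$ are at most $(1-j)W$. By \eqref{cell} and \eqref{chi} we get $j=2$, $\chi=-W$ and $H^1(F_0,N\otimes H^{-2})\ne0$, where $N\subset T_Y|_{F_0}$ is the part of weight $W$.

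Identify $N$ with the locus in $U$ fixed by the $W$-th roots of unity. The weight zero sections of a very ample power $H^k$ restrict on $N$ to sections of $\mathrm{Sym}^k(N^*\otimes H)$. These have no common zero off the zero section, because every nontrivial orbit in $N$ ends in the sink. So $N^*\otimes H$ is nef and $N^*\otimes H^2$ is ample. Le Potier's theorem gives $H^q(F_0,N\otimes H^{-2})=0$ for $q\le\dim F_0-e$. Hence (A) holds.

\smallskip
\emph{Step 2. Orders of poles.}
From now on $c|_U=0$. Then $c$ is the coboundary of a nonzero principal part $\mathfrak p$ of weight $\chi$, with poles on the divisorial part of $Y\setminus U$. Let $Z=\sum k_SS$ be its polar divisor and $B=jH-Z$. Thus $\mathfrak p$ is a section of $\mathcal A\otimes B^{-1}$ on the scheme $Z$, nonzero on each reduced component. Each component $S$ is the closure of a cell $S_F$, where $F$ has exactly one negative tangent weight.

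For $k$ large, take any nonzero section of $H^k$ of weight $kW$, and let $k\Gamma$ be its divisor. By \eqref{cell}, $\Gamma$ contains $Y\setminus U$. Let $\vartheta>0$ be minimal such that $Z\le\vartheta\Gamma$. Call a component $S=\overline{S_F}$ of $Z$ \emph{extremal} if it does not appear in $\vartheta\Gamma-Z$, and fix one.

Linearize invariant divisors so that their canonical sections are invariant. Then $\wt_F\Gamma=w(F)-W$. Also $\wt_F(\vartheta\Gamma-Z)\ge0$ by \eqref{cell}, and in case of equality $\vartheta\Gamma-Z$ does not contain $F$. Applying \eqref{cell} to $\mathfrak p|_{S_F}$ gives
\begin{equation}\label{chain}
(1-j)W\le-\tfrac j2W\le\chi\le(1-j)w(F)+\wt_FZ\le(1-j)w(F)-\vartheta\,(W-w(F)).
\end{equation}
Hence $\vartheta\le j-1$. If $\vartheta=j-1$, then all these inequalities are equalities. Moreover
\begin{equation}\label{big}
B|_S\sim_\Q(j-\vartheta)H|_S+(\vartheta\Gamma-Z)|_S,
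\end{equation}
where $j-\vartheta\ge1$ and the last term is effective.

\smallskip
\emph{Step 3. A foliation on $S$.}
Since $H^1(Y,H^{-j})=0$, the principal part $\mathrm{div}\,\mathfrak p$ is that of a section of $H^{-j}$ on $U$ of weight $\chi>-jW$. This section is zero by \eqref{cell}. At a general point of a component $\{z=0\}$ of $Z$, write $\mathfrak p=z^{-l}\tilde v$. The top pole of the divergence is $-lz^{-l-1}\tilde v(z)$, so $\tilde v$ is tangent to that component.

Thus the image $v$ of $\mathfrak p$ in $T_Y\otimes B^{-1}|_Z$ is tangent to every component of $Z$. It is nonzero on $S$, since $H^0(S,B^{-1})=0$ by \eqref{big}. It lifts to the normalization of $S$, and defines there a rank one foliation of positive degree on general complete intersection curves. By the theorem of Bogomolov and McQuillan \cite[Theorem 1]{KST}, the closure $C$ of a general leaf is a rational curve. On the normalization of $C$, $v$ gives a nonzero section of $T_{\PP^1}\otimes B^{-1}$. So $1\le B\cdot C\le2$.

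Suppose that $B\cdot C=2$, so that $v$ has no zero on $C$. Its local flows preserve $Z_{\rm red}$. Hence $C$ lies in the smooth locus of $Z_{\rm red}$, and $Z\cdot C=k_S\,S\cdot C$. The normal bundle of the compact leaf $C$ in $S$ has a holomorphic connection, so it has degree zero and $rH\cdot C=2+S\cdot C$. If $k_S\ge2$, then $v$ is defined modulo $\mathcal I_S^2$ and induces a holomorphic connection on $\mathcal I_S/\mathcal I_S^2|_C$, so $S\cdot C=0$. In all cases $Z\cdot C=S\cdot C$. This gives $jH\cdot C=2+S\cdot C=rH\cdot C$, contrary to $j\ne r$.

So $B\cdot C=1$. By \eqref{big} and \eqref{chain},
\[j=2,\quad\chi=-W,\quad\vartheta=1,\quad H\cdot C=1,\quad(\Gamma-Z)\cdot C=0,\]
and equality holds throughout \eqref{chain}. This is true for every choice of $\Gamma$ and every extremal $S$.

\smallskip
\emph{Step 4. Suppose that $F_\infty$ is an extremal component.}
All nonzero sections of $H^k$ of weight $kW$ vanish on $kZ$. They all have the same order along $F_\infty$, since this order is determined by the weight. So they inject into $H^0(F_\infty,k(H-Z))$. For large $k$ they also surject onto $H^0(F_0,H^k)$. If $F_0$ were a divisor, $(H-Z)|_{F_\infty}$ would be big. But it has degree zero on the covering curves $C$. So (C) holds.

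\smallskip
\emph{Step 5. Suppose that it is not.}
Then $t=w(F)>0$ for each extremal $S=\overline{S_F}$. By equality in \eqref{chain}, $v$ is a vector field of weight $t$ in equivariant local trivializations of $S_F$ and $B$. No tangent weight exceeds $t$. So $t$ is a tangent weight, and $v$ is a constant vector of weight $t$ in each fibre of $S_F\to F$. The leaves are therefore affine lines.

A section of weight $a\ge0$ of a very ample $H^k$ has weighted degree $kt-a$ on the fibres. On a leaf it is a polynomial of degree at most $k$. Its coefficient of degree $k$ vanishes unless $a=0$, depends only on the base point in $F$, and defines a section of $k(H-B)|_F=k(Z-H)|_F$. Some of these sections are nonzero, because $H\cdot C=1$. Since $(\Gamma-Z)|_F$ is effective, the nonzero ones vanish nowhere and are proportional. Hence all leaves have the same point at infinity.

So $S$ is swept out by rational curves of degree one through a fixed point. Every curve in $S$ is then numerically proportional to $C$ \cite[IV.3.13.3]{Kol}. It follows that $\Gamma-Z$ is disjoint from each extremal component. As $\Gamma$ is connected, $\Gamma=Z$ and all components are extremal.

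The source misses the ample divisor $\Gamma$, so it is a point. Every other fixed point lies in some extremal $\overline{S_F}$. It has $w\le w(F)$, since sections of $H^k$ of weight larger than $kw(F)$ vanish on $S_F$. Taking the extremal component with the largest $w(F)$ gives (B).
\end{proof}

\subsection{Proof of Theorem~\ref{thm van}}
Since $j=2$ and $\chi=-W$, Lemma~\ref{lem key} applies to the reversed action too. In each of its three cases the source is not a divisor, because $m\ge3$. Therefore (C) occurs for neither action.

Consider an orbit of $H$-degree one with stabilizer of order $t$. On its normalized closure, $T_Y$ splits equivariantly as $\bigoplus\cO(a_i)$. Here $\sum a_i=r$, some $a_i$ is at least $2$, and $ta_i=t_i-t_i'$, where $t_i,t_i'$ are the tangent weights at the two ends. We claim that $r\ge m$.

If (A) holds for one of the actions, use an orbit from source to sink with $t=W$. Then $0\le t_i\le W$ and $-W\le t_i'\le0$. If one of the ends is an isolated fixed point, all $a_i\ge1$. Otherwise (A) holds for both actions, with multiplicities $e,e'$. Counting the weights equal to $0$ or $\pm W$ gives
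\[2(r-m)=e+e'-\dim F_0-\dim F_\infty\ge0 .\]

If (B) holds for both actions, with components $F$ and $F'$, then $w(F')\le w(F)$. After reversing if necessary, $t:=w(F)\ge W/2$. Use an orbit from $F$ to the sink with tangent weight $t$. All $t_i'$ are negative. We have $t_i\ge0$ for $m-1$ indices, and $t_i\ge t-W\ge-t$ for the last one. So $m-1$ of the $a_i$ are positive and the last is nonnegative. As some $a_i\ge2$, the claim follows.

By the Kobayashi-Ochiai theorem, $Y$ is $\PP^m$ or a quadric, with $H=\cO(1)$. Finally $H^1(\PP^m,T(-2))=0$.\qed

\section{Automorphisms and degenerations of the pair}\label{sec aut}

In this section $n\ge3$. Put $V_i=H^1(D,T_D\otimes L^{-i})$.

\begin{lem}\label{lem triv}
$G$ acts trivially on $V_i$ for $i\ge2$. It also acts trivially on $V_1$, unless $L$ is primitive and $\alpha$ is an integer at least $3$.
\end{lem}

\begin{proof}
We may assume that the reductive group $G$ is nontrivial, so that $\C^*$ acts nontrivially on $D$. Write $L=dH$ with $H$ primitive, so that $-K_D=rH$ with $r=d(\alpha-1)$. If $di=r$, then $V_i=H^{n-2,1}(D)$ equivariantly, and a connected group acts trivially on it. If $di\ge2$ and $di\ne r$, then by Theorem~\ref{thm van} either $V_i=0$, or $D$ is a quadric, $G$ is semisimple and $V_i=H^{1,1}(D)$. The only remaining case is $di=1<r$.
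\end{proof}

\subsection{An equivariant normal form}
Following Pinkham \cite{Pin}, we view $X$ as a deformation of negative weight of the affine cone over $D$. Let
\[\mathcal R=\bigoplus_{k\ge0}H^0(X,kD),\qquad R=\bigoplus_{k\ge0}H^0(D,L^k).\]
Kodaira vanishing gives $R=\mathcal R/s$. A graded linear splitting identifies $\mathcal R$ with $R[s]$, with product
\[f*g=fg+\sum_{i\ge1}s^i\,m_i(f,g),\]
where $m_i:\mathrm{Sym}^2R\to R$ has degree $-i$.

Symmetric Hochschild $2$-cocycles modulo coboundaries form the space $T^1$ of first order deformations of $R$. Since $R$ is normal, restriction to the punctured cone embeds $T^1$ in the $H^1$ of its tangent bundle \cite{Sch}. As $H^1(D,L^{-i})=0$, this gives $G$-equivariant injections $T^1_{-i}\subset V_i$. The class of $m_1$ maps to $\pm\kappa$: it is the extension class of the normal sequence of the punctured cone over $D$ inside the punctured cone over $X$.

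\begin{prop}\label{prop normal}
Let $\lambda$ be a one-parameter subgroup of $G$, and let $\Lambda$ be $\{0\}$ or $\mathbb Z_{\ge0}$. If the $\lambda$-weights of $\kappa$ lie in $\Lambda$, then the splitting can be chosen so that the $\lambda$-weights of all the $m_i$ lie in $\Lambda$.
\end{prop}

\begin{proof}
Write $m_i=\sum_wm_{i,w}$ for the weight decomposition, which is finite on each graded piece. Suppose that $m_1,\dots,m_{i-1}$ have weights in $\Lambda$. By associativity, the coboundary of $m_i$ is quadratic in them, so it has weights in $\Lambda$. Thus $m_{i,w}$ is a cocycle for $w\notin\Lambda$. Its class vanishes, by hypothesis if $i=1$ and by Lemma~\ref{lem triv} if $i\ge2$. So it is the coboundary of a linear map $\psi_w:R\to R$ of degree $-i$ and weight $w$.

Changing the splitting by $\pm s^i\sum_{w\notin\Lambda}\psi_w$ removes these terms and leaves $m_1,\dots,m_{i-1}$ unchanged. On each graded piece of $R$, this sum is finite and the process stops.
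\end{proof}

\begin{cor}\label{cor lift}
If $G\cdot\kappa$ is closed, then the action of $G_\kappa^\circ$ on $L$ is induced by a connected group of automorphisms of $(X,D)$ preserving $dV$.
\end{cor}

\begin{proof}
The reductive group $G_\kappa^\circ$ is generated by one-parameter subgroups. By Proposition~\ref{prop normal}, each of them acts on the algebra $\mathcal R$ and fixes $s$. The resulting automorphisms multiply $dV$ by a constant. This constant is $1$, because $dV_L$ is preserved.
\end{proof}

\subsection{Necessity of the orbit condition}

\begin{prop}\label{prop nec}
If a $\keb$ metric exists for some $\beta\in(0,1)$, then $G\cdot\kappa$ is closed.
\end{prop}

\begin{proof}
The admissible angles form an interval with lower end $\beta_*$, by \cite{LS}, see \cite[Proposition 2.1]{BG}. So we may take $\beta$ rational. By Berman's theorem \cite[\S4.3]{Ber}, every normal test configuration of $(X,(1-\beta)D)$ with zero logarithmic Donaldson-Futaki invariant is a product.

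Choose a one-parameter subgroup $\lambda$ such that $\kappa_0=\lim_{t\to0}\lambda(t)\kappa$ exists and has a closed orbit \cite{Kem}. Apply Proposition~\ref{prop normal} with $\Lambda=\mathbb Z_{\ge0}$, and equip $R[s,t]$ with the product
\[fg+\sum_{i,w}s^it^w\,m_{i,w}(f,g).\]
For $t\ne0$ it is conjugate to $*$ by $\lambda(t)$. We obtain a finitely generated algebra, flat over $\C[s,t]$, whose fibres over $s=0$ equal $R$. Normality of fibres is open, and the grading contracts everything to the vertices of these cones. So all fibres are normal, and so is the algebra.

Its Proj over $\C[t]$ is a normal test configuration for $X$, in which the closure of $D\times\C^*$ is $\{s=0\}=D\times\C$. The central fibre $X_0$ is smooth along $D$, with normal bundle $L$ and extension class $\kappa_0$.

Write the dimension and the total $\lambda$-weight of $R_k$ as
\[a_0k^{n-1}+a_1k^{n-2}+\cdots,\qquad b_0k^n+b_1k^{n-1}+\cdots.\]
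By the definition of $G$, equivariant Riemann-Roch gives $2a_1=(n-1)(\alpha-1)a_0$ and $2b_1=n(\alpha-1)b_0$. The Futaki invariant of $D$ vanishes, that is $a_1b_0=a_0b_1$. Hence $b_0=b_1=0$. The total weight of $H^0(X_0,kD)=\bigoplus_{i\le k}R_i$ is then $O(k^{n-1})$. The logarithmic Donaldson-Futaki invariant is a linear combination of $b_0$ and of the coefficients of $k^{n+1}$ and $k^n$ in this weight. So it vanishes.

Thus $(X_0,D)\simeq(X,D)$, and an automorphism of $(D,L)$ carries $\kappa_0$ to $\kappa$. This automorphism normalizes $G$, so $G\cdot\kappa$ is closed.
\end{proof}

\section{The Tian-Yau potential and its Hessian}\label{sec TY}

We return to $n\ge2$. Set
\[j=\min(j_0,\lfloor\alpha\rfloor),\qquad\nu_0=\frac jb,\qquad\nu=\min(\nu_0,n)>1,\qquad
F(\ep)=\begin{cases}\ep^\nu&\text{if }\nu_0\ne n,\\ \ep^n\log\frac1\ep&\text{if }\nu_0=n.\end{cases}\]
The numbers $\nu_0-n$ and $j_0-(\alpha-1)$ have the same sign. For $u$ in a compact subset of $(0,\infty)$,
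\begin{equation}\label{rate}
F(u\ep_\beta)=(c\,u^\nu+o(1))(\beta-b),
\end{equation}
with $c=1/n$ if $\nu_0=n$ and $c=1$ otherwise. Fix $\gamma$ with
\[\max\big(1,\tfrac\nu2\big)<\gamma<\min\big(n,\tfrac{j+1}{2b}\big).\]
Estimates at infinity are meant with all scale invariant derivatives for the cone metric, and locally uniformly in $h$.

\subsection{Construction of the potential}
There are charts $(z,w)$ along $D=\{z=0\}$ with transition maps
\begin{equation}\label{atlas}
z'=g(w)\,z\,(1+O(z^j)),\qquad w'=f(w)+O(z^j).
\end{equation}
For $j=1$ any charts will do. For $j\ge2$ and $n\ge3$, lift linear charts of $L$ through the isomorphism modulo $\mathcal I_D^j$. The coefficient of $z^j$ in $z'$ is a cocycle with values in $L^{1-j}$, and it can be removed because $H^1(D,L^{1-j})=0$. For the diagonal in $\PP^1\times\PP^1$, where $j=2$, take charts in which the exchange of the factors is $z\mapsto-z$.

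The coefficient of $z^j$ in $w'$ defines a class $\kappa_j\in H^1(D,T_D\otimes L^{-j})$, and $\kappa_1=\pm\kappa$. If $\kappa_j=0$, this coefficient can be removed, so that $j_0>j$. Hence $\kappa_j\ne0$ when $\nu_0\le n$.

Each chart identifies a piece of $X$ with a piece of $L$. Say that a function has \emph{type $j$} if it equals $\mathrm{Re}(z^jA(w))+O(|z|^{j+1})$ with $A$ smooth. The function $\log(dV/dV_L)$ has type $j$ in each chart, since a first nonzero term of order $0<i<j$ would be a global holomorphic section of $L^{-i}$.

The next statement is the theorem of Tian and Yau in the form that we need.

\begin{prop}\label{prop TY}
For $h\in\cH$ there are a smooth hermitian metric on $\cO_X(D)$ extending $h$ and a strictly plurisubharmonic function $\Phi_h$ on $M$ such that
\[(dd^c\Phi_h)^n=dV,\qquad\Phi_h=|s|^{-2b}\big(1+O(|s|^{2b\gamma})\big),\]
and $\log(|s|^{-2b}/\varrho)$ has type $j$ in each chart. The extension and the remainder, in its weighted norms, depend smoothly on $h$. If $g\in\Aut(X,D)$ preserves $dV$, then $g^*\Phi_h=\Phi_{g^*h}$.
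\end{prop}

\begin{proof}
Glue the functions $\log|\zeta|_h^2$ of the charts by a partition of unity to define $\log|s|^2$, and let $\Phi^0=|s|^{-2b}$. The error $\log\big((dd^c\Phi^0)^n/dV\big)$ has type $j$, and its leading coefficient is a smooth section of $L^{-j}$. Adding $\mathrm{Re}(\zeta^jA)$ to $\log\Phi^0$ changes the leading term by $\Delta_C\big(\varrho\,\mathrm{Re}(\zeta^jA)\big)$. The function $\varrho\,\overline{\zeta^jA}$ has bidegree $(1,1-\nu_0)$. So by \eqref{cone lap} the relevant operator is $n(1-\nu_0)-\Box$, which is invertible. We can thus make the error $O(|s|^{j+1})$.

Extend $\Phi^0$ to a strictly plurisubharmonic function on $M$, by taking a regularized maximum with $C+|s|_1^{-b}$, where $|\cdot|_1$ is positively curved and $C$ is large. On an asymptotically conical Kähler manifold with radius $R$, a Monge-Ampère error $O(R^{-2\gamma})$ with $1<\gamma<n$ is corrected by a unique potential which is $O(R^{2-2\gamma})$ \cite[Theorem 2.1]{CH}. This defines $\Phi_h$. The Laplacian is an isomorphism between the corresponding weighted spaces, so the implicit function theorem gives the smooth dependence.

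Two smooth extensions of $h$ whose errors are $O(|s|^2)$ agree up to $O(|s|^2)$, by the same invertibility with $j=1$. The resulting potentials differ by a function tending to zero at infinity, so they coincide by the maximum principle. This proves the last assertion.
\end{proof}

\subsection{The Hessian}
Write $\Phi=\Phi_h$, use the metric $\omega_h=dd^c\Phi$, and set
\[\xi=\nabla^{1,0}\Phi,\qquad\cK=\dbar\xi,\qquad Q=\Phi-|\partial\Phi|^2 .\]
We have $\dbar Q=-\partial\Phi\circ\cK$. Since $\Delta\Phi=n$ and $\Ric\omega_h=0$, commuting derivatives gives
\begin{equation}\label{bochner}
\dbar^*\cK=0,\qquad\Delta Q=-|\cK|^2 .
\end{equation}
An integrated form of this identity is used in \cite[Theorem 6.1]{BG}.

\begin{prop}\label{prop Q}
We have $0<Q\le\Phi$ and $Q=O(\Phi^{1-\nu})$, with an extra factor $\log(2+\Phi)$ if $\nu_0=n$. There is a positive continuous function $\mm$ on $\cH$ such that
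\begin{equation}\label{mass}
\ep^n\int_M\frac{|\cK|^2\,dV}{(1+\ep\Phi)^n}=(\mm(h)+o(1))\,F(\ep)\qquad\text{as }\ep\to0 .
\end{equation}
If $\nu_0\le n$, then $\mm(h)=c\,\|\kappa_j\|_h^2$ with $c$ independent of $h$.
\end{prop}

\begin{proof}
In a chart, $\Phi=\varrho+u+O(\varrho^{1-\gamma})$ with $u=\varrho\,(z^jA+\overline{z^jA})$. Linearizing the definition of $\xi$ gives
\[\xi=\xi_C+\xi_1+O(\varrho^{\frac12-\gamma}),\qquad\xi_1=\nabla^{1,0}(u-\xi_Cu)=\nu_0\,z^j\,\nabla^{1,0}(\varrho A).\]
Thus $\cK=\cK_0+O(\varrho^{-\gamma})$, where $\cK_0=\dbar\xi_1=O(\varrho^{-\nu_0/2})$.

We next check that $Q\to0$ at infinity. We have $Q\,(dd^c\Phi)^n=\Phi^{n+1}(dd^c\log\Phi)^n$ near $D$, and likewise for $\Phi^0$. Since $dd^c\log\Phi^0$ is smooth across $D$, the function $Q$ attached to $\Phi^0$ is $O(|s|^{2-2b})$. Passing to $\Phi$ changes it by $O(\Phi^{1-\gamma})$.

By \eqref{bochner}, $Q$ is therefore the Green potential of $|\cK|^2$. The Green function is $O(\mathrm{dist}^{2-2n})$, which gives the stated decay. If $\cK\equiv0$, then $\xi$ extends to a nonzero holomorphic vector field on $X$ vanishing along $D$. This forces $(X,\cO(D))=(\PP^n,\cO(1))$ by \cite{Wahl}, which is excluded. So $Q>0$, and $Q\le\Phi$ by definition.

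If $\nu_0>n$, then $\cK\in L^2$, and \eqref{mass} holds with $\mm(h)=\|\cK\|_{L^2}^2$.

Suppose that $\nu_0\le n$, so that $\gamma>\nu_0/2$. Then $\cK_0$ is the leading term of $\cK$. It is globally defined on $L\setminus D$, and $\dbar^*\cK_0=0$. It vanishes on $\bar\xi_C$, and it is symmetric because $\xi_1$ is a gradient. So it is the horizontal lift of a $(0,1)$-form $k$ on $D$ with values in $T_D\otimes L^{-j}$. By \eqref{atlas}, the projections to $D$ of the local fields $\xi_1$ differ by $\pm\nu_0$ times the cocycle defining $\kappa_j$. Hence $k$ represents $\pm\nu_0\kappa_j$.

Let $\tilde v$ be the horizontal lift of a smooth section $v$ of $T_D\otimes L^{-j}$, and let $\chi\ge0$ be a bump function. Since $\cK_0$ is horizontal,
\[0=\int\langle\cK_0,\dbar(\chi(\varrho)\tilde v)\rangle\,dV_L=c\int_D\langle k,\dbar v\rangle\,\Theta_h^{n-1},\qquad c>0 .\]
So $k$ is harmonic. Finally $|\cK|^2=\varrho^{-\nu_0}\big(|k|_h^2+O(\varrho^{\nu_0/2-\gamma})\big)$, and
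\[\ep^n\int_1^\infty\varrho^{n-1-\nu_0}(1+\ep\varrho)^{-n}d\varrho\sim c\,F(\ep).\]
This proves \eqref{mass} and the formula for $\mm$.
\end{proof}

\section{The approximate solution and linear analysis}\label{sec lin}

From now on $h$ stays in a compact subset of $\cH$, $\ep\to0$, and
\[0\le\eta:=\beta-b\le C\,F(\ep).\]
All estimates are uniform in this range.

\subsection{The approximate solution}
Put
\[p=\frac\beta b,\quad x=\ep\Phi_h,\quad q=\ep Q,\quad\sigma=\frac{x^p}{1+x^p},\qquad\phi=\frac1\beta\log(1+x^p),\quad\omega=dd^c\phi .\]
For the metric $dd^cx$ we have $|\partial x|^2=x-q$, and
\begin{equation}\label{omega}
\omega=\frac\sigma{bx}\Big(dd^cx+(p-1-p\sigma)\frac{i\partial x\wedge\dbar x}x\Big).
\end{equation}
The form in brackets has eigenvalues $1$ and $p(1-\sigma)(1-\frac qx)+\frac qx$. So $\omega>0$, because $0<q\le x$. Taking determinants and using $\mu/\beta=1+n/p$, we get the exact formula
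\begin{equation}\label{error}
\begin{gathered}
\omega^n=e^P\cdot p\,b^{-n}\ep^n\,e^{-\mu\phi}\,dV,\\
P=n\Big(1-\frac1p\Big)\log\sigma+\log\Big(1+\frac{x^p+1-p}p\cdot\frac qx\Big).
\end{gathered}
\end{equation}
We write $V=\int_M\omega^n=(2\pi)^nD^n$ and $\langle f\rangle=V^{-1}\int_Mf\,\omega^n$.

\subsection{Functional spaces}
Fix a small Hölder exponent $a>0$. There are two zones.

\smallskip
$\bullet$ \emph{The zone $x\le2$.} Here $x\ge c\ep$ and $\eta\log\ep\to0$, so $x^p=(1+o(1))x$. By \eqref{omega},
\begin{equation}\label{inner}
b\,\omega=(1+O(x)+o(1))\,\ep\,\omega_h,
\end{equation}
and the two metrics are uniformly equivalent, with scale invariant derivatives. We cover this zone by balls of radius $c\sqrt\sigma$, and use the usual $C^{k,a}$ norms after rescaling each ball to unit size.

\smallskip
$\bullet$ \emph{The zone $x\ge1$, including $D$.} We use the charts $(\hat z,w)=(\ep^{-1/2b}z,w)$ and Donaldson's conic Hölder norms $C^{0,a}$ and $C^{2,a}$ of angle $2\pi\beta$ \cite{Don}. The latter controls $f$, $df$ and $dd^cf$. The space $C^{2,a}$ is an algebra. It contains the smooth functions, $|\hat z|^{2\beta}$, and the functions which are $O(|\hat z|^{2b\gamma})$ with scale invariant derivatives, since $2b\gamma>(2+a)\beta$. By Proposition~\ref{prop TY}, $\log(x/\varrho(\hat z,w))\to0$ in $C^{2,a}$ on bounded sets. Hence
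\begin{equation}\label{outer}
\omega-\beta^{-1}dd^c\log(1+\varrho^p)\longrightarrow0\quad\text{in }C^{0,a}\text{ on bounded sets}.
\end{equation}

To compare with $L$ globally, choose near $D$ a smooth retraction $\pi$ onto $D$ and a smooth isomorphism $\cO_X(D)\simeq\pi^*L$ extending the identity. Then $s$ defines a map $\Psi$ to $L$. The map $\Psi_\ep=\ep^{-1/2b}\Psi$ tends to the identity in the rescaled charts, and it is $(1+o(1))$-bi-Lipschitz for the conic metrics on bounded sets. Limits on $L$ are taken through $\Psi_\ep$. In particular $\omega\to\omega_*$ and $\sigma\to\sigma_*:=\varrho/(1+\varrho)$ on $L\setminus D$.

\smallskip
Let $\|f\|_{k,\delta}$ be the supremum, over the balls and charts above, of $\sigma^\delta\|f\|_{C^{k,a}}$. Fix
\[\max(0,\nu-2)<\delta<\nu-1\le n-1 .\]
Let $\cL=\Delta_\omega+\mu$. It is Fredholm of index zero \cite{Don}, and the local Schauder estimates give
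\begin{equation}\label{schauder}
\|f\|_{2,\delta}\le C\big(\|\cL f\|_{0,\delta+1}+\sup\sigma^\delta|f|\big).
\end{equation}
As in \cite[Proposition 7.1]{BG}, we use that Donaldson's estimate on the flat cone is uniform for $\beta$ near $b$. This uniformity also follows from Simon's blow-up argument \cite{Sim} applied to the derivatives $\partial_wf$: a harmonic function of growth order $1+a<\min(2,1/b)$ on the flat cone of angle $2\pi b$ is an affine function of $w$.

\begin{lem}\label{lem error}
We have $\|P\|_{0,\delta+1}=O(F(\ep))$. In particular $\|P\|_{0,0}=o(1)$.
\end{lem}

\begin{proof}
On $\{x\le2\}$, Proposition~\ref{prop Q} gives $q=O(F(\ep)x^{1-\nu})$. By \eqref{error}, $P=O\big(\eta(1+|\log\sigma|)+q\big)$ with derivatives, and $\delta+1>\nu-1$. On $\{x\ge1\}$, the first term of $P$ is $O(\eta)$ in $C^{0,a}$. The second is $O\big(F(\ep)x^{p-\nu}\log(2+x)\big)$ with scale invariant derivatives. It decays like a fixed positive power of the distance to $D$, so it is $O(F(\ep))$ in $C^{0,a}$ for small $a$. The last assertion follows from $\sigma\ge c\ep$ and $F(\ep)\ep^{-\delta-1}\to0$.
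\end{proof}

\subsection{The kernel on the cone}
Let $\cL_*=\Delta_{\omega_*}+\mu_*$. Let $\cE_*$ be the span of $\sigma_*-\frac n{n+1}$ and of the functions $\sigma_*\theta$, $\theta\in T_h\cH$. The next lemma is in \cite[\S7.3]{BG} for small $\delta$; we give a direct proof in our range.

\begin{lem}\label{lem ker}
$\cE_*$ is the space of real solutions of $\cL_*f=0$ on $L\setminus D$ with $|f|\le C\sigma_*^{-\delta}$.
\end{lem}

\begin{proof}
We have $\Delta_{\omega_*}=b(1+\varrho)(\Delta_C+\xi_C\bar\xi_C)$. Expand $f$ on the level sets of $\varrho$ in eigensections of $\Box$ on the bundles $L^i$. By conjugation it suffices to treat $i\ge0$. By \eqref{cone lap}, such an eigensection extends to a $\Delta_C$-harmonic function $u$ of bidegree $(k,l)$, with $l\ge0$ and $k-l=i/b$. Write the corresponding component of $f$ as $u\,(1+\varrho)^{-k}v(\sigma_*)$. The equation becomes, for $t\in(0,1)$,
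\[\big(t^{n+k+l}(1-t)^{1+k-l}v'\big)'=(k-1)(k+n+1)\,t^{n+k+l-1}(1-t)^{k-l}\,v .\]
The solution which is singular at $0$ gives a component of size $\varrho^{1-n-(k+l)/2}$. The one which is singular at $1$ gives a component unbounded near $D$. Both are excluded, so $v$ is regular on $[0,1]$ and unique up to scale.

If $v\ne0$, multiplying by $\bar v$ and integrating gives $k\le1$. As $1/b>1$, it follows that $i=0$, and $u=\varrho^k\theta$ with $\Box\theta=k(k+n-1)\theta$. So $k=0$ or $k=1$. The regular solutions are then $v=t-\frac n{n+1}$ and $v=1$ respectively.
\end{proof}

\subsection{Uniform invertibility}
Fix $\beta$, and regard $(h,\log\ep)\in\cH\times\mathbb R$ as the parameter. For a tangent vector $e$, set
\[\tau_e=\partial_e\phi-\langle\partial_e\phi\rangle,\qquad\text{where }\ \partial_e\phi=b^{-1}\sigma\,\partial_e\log x .\]
By Proposition~\ref{prop TY}, the derivatives of $\log x$ in the parameters are bounded for $\|\cdot\|_{2,0}$. So, in local coordinates on the parameter space,
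\begin{equation}\label{param}
\|\tau_e\|_{0,0}+\sup|dd^c\partial_e\phi|_\omega\le C|e|,\qquad\sup|\partial_e\tau_{e'}|\le C|e||e'| .
\end{equation}
The law of $\sigma_*$ under $\omega_*^n/V$ is $nt^{n-1}dt$, with mean $\frac n{n+1}$. Hence $e\mapsto\tau_e$ converges to an isomorphism onto $\cE_*$, and
\begin{equation}\label{gram}
\langle\tau_e^2\rangle\ge c|e|^2 .
\end{equation}
Let $\cE$ be the space of the functions $\tau_e$.

\begin{prop}\label{prop inv}
For small $\ep$ and any $g\in C^{0,a}$, there are unique $f\in C^{2,a}$ and $e$ such that $\cL f-\tau_e=g$ and $f\perp\cE$ in $L^2(\omega^n)$. Moreover $\|f\|_{2,\delta}+|e|\le C\|g\|_{0,\delta+1}$.
\end{prop}

\begin{proof}
The problem has index zero, so it suffices to prove the estimate. Since $|\partial x|^2\le x$,
\[\Delta_{dd^cx}\,x^{-\delta}\le-\delta(n-1-\delta)\,x^{-\delta-1}.\]
By \eqref{inner} there is a fixed $x_0>0$ such that $\cL x^{-\delta}\le-c\,x^{-\delta-1}$ on $\{x\le x_0\}$. The maximum principle for $x^\delta f$ and \eqref{schauder} give
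\begin{equation}\label{barrier}
\|f\|_{2,\delta}\le C\Big(\|\cL f\|_{0,\delta+1}+\sup_{x\ge x_0}|f|\Big).
\end{equation}

Suppose that the estimate fails along a sequence with $\ep\to0$, $\|f\|_{2,\delta}+|e|=1$ and $\|g\|_{0,\delta+1}\to0$. After extraction, $h$ and $e$ converge, $\tau_e\to\tau_*\in\cE_*$, and $f\to f_*$ uniformly on compact subsets of $L$ and in $C^2_{\rm loc}(L\setminus D)$. Then $\cL_*f_*=\tau_*$, and $f_*\perp\cE_*$ by dominated convergence.

The gradient of $f_*$ is bounded near $D$ and is $O(\varrho^{-\delta-1/2})$ near the vertex. As $\delta<n-1$, we may integrate by parts, and $\int\tau_*^2=\int f_*\cL_*\tau_*=0$. Hence $e\to0$, and $f_*=0$ by Lemma~\ref{lem ker}. Now \eqref{barrier} gives $\|f\|_{2,\delta}\to0$, a contradiction.
\end{proof}

\section{Estimating the Ding functional}

For a plurisubharmonic function $\psi$ on $M$ with $\psi+\log|s|^2$ bounded, the Ding functional is
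\[\cD_\beta(\psi)=-\mathbf E(\psi)-\frac1\mu\log\int_Me^{-\mu\psi}dV,\]
where $\mathbf E$ is the Monge-Ampère energy. Its first variation is
\begin{equation}\label{dD}
d\cD_{\beta,\psi}(u)=\int_Mu\,\Big(\frac{e^{-\mu\psi}dV}{\int_Me^{-\mu\psi}dV}-\frac{(dd^c\psi)^n}V\Big).
\end{equation}
At $\psi=\phi$, this is $o(1)\sup|u|$ by Lemma~\ref{lem error}.

\begin{prop}\label{prop ding}
There are $c_0>0$ and a function $C(\beta)$, independent of $h$ and $\ep$, such that
\[\cD_\beta(\phi)=C(\beta)+c_0\,\mm(h)F(\ep)-\frac{n\eta}{\mu\mu_*}\log\ep+o(F(\ep)).\]
\end{prop}

\begin{proof}
\emph{Step 1. The critical angle.}
Let $\beta=b$. By \eqref{error},
\[\frac{\omega^n}V=(1+q)\,d\lambda,\qquad d\lambda:=\frac{\ep^n\,dV}{b^nV\,(1+x)^{n+1}},\]
and $d\lambda$ is proportional to $e^{-\mu_*\phi}dV$. Let $A=\int q\,d\lambda$, which is $O(F(\ep))$. Then $d\lambda$ has mass $1-A$, and $\int\sigma\,d\lambda\to\frac n{n+1}$. Since $\ep\partial_\ep\phi=\sigma/b$, formula \eqref{dD} gives
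\[b\,\ep\partial_\ep\cD_b(\phi)=\int\sigma\Big(\frac A{1-A}-q\Big)d\lambda=\int\Big(\frac n{n+1}-\sigma\Big)q\,d\lambda+o(F(\ep)).\]
For the metric $dd^cx$ we have $\Delta q=-|\cK|^2$ and
\[\Delta(1+x)^{-n}=-\frac{n(n+1)}{(1+x)^{n+1}}\Big(\frac n{n+1}-\sigma+\frac q{1+x}\Big).\]
The last term contributes $O(A\sup q)=o(F(\ep))$. We integrate by parts, with no boundary term at infinity, and obtain
\[\ep\partial_\ep\cD_b(\phi)=\frac{\ep^n}{n(n+1)b^{n+1}V}\int_M\frac{|\cK|^2\,dV}{(1+x)^n}+o(F(\ep)).\]
Now use \eqref{mass} and $\int_0^\ep F(t)\,dt/t\sim F(\ep)/\nu$. This gives the expansion, with a constant term that may depend on $h$. It does not, because $\partial_e\cD_b(\phi)=o(|e|)$ by \eqref{dD}.

\smallskip
\emph{Step 2. Varying the angle.}
Fix $(h,\ep)$. The function
\[\partial_\beta\phi=\beta^{-2}\big(\sigma\log\sigma+(1-\sigma)\log(1-\sigma)\big)\]
is uniformly bounded. So \eqref{dD} and \eqref{error} give
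\[\frac d{d\beta}\cD_\beta(\phi)=o(1)+\frac1{\mu^2}\log\int_Me^{-\mu\phi}dV+\frac1\mu\frac{\langle\phi\,e^{-P}\rangle}{\langle e^{-P}\rangle}.\]
By \eqref{error}, the logarithm equals $-n\log\ep+\log(b^nV)+o(1)$. As $\phi=-\beta^{-1}\log(1-\sigma)$, the last quotient tends to $-b^{-1}\int_0^1nt^{n-1}\log(1-t)\,dt$, by \eqref{inner} and \eqref{outer}. Thus the derivative is $-n\mu^{-2}\log\ep+C+o(1)$, with $C$ independent of $h$. Integrating from $b$ to $\beta$ finishes the proof.
\end{proof}

\begin{lem}\label{lem futaki}
Let $v$ be a real holomorphic vector field on $X$, tangent to $D$ and preserving $dV$. Then $d\cD_{\beta,\psi}(v\psi)=0$ for every conic Kähler potential $\psi\in\phi+C^{2,a}$.
\end{lem}

\begin{proof}
The function $v\psi$ is bounded, and $\int(v\psi)e^{-\mu\psi}dV=0$ because $v$ preserves $dV$. The other term, $\int(v\psi)(dd^c\psi)^n$, is independent of $\psi$ and $\beta$ by the cocycle property of $\mathbf E$. So we may evaluate $d\cD_{\beta,\psi}(v\psi)$ at $\beta=b$ and $\psi=\phi$. By Proposition~\ref{prop TY}, $v\phi=\partial_e\phi$, where $e$ is the infinitesimal action of $v$ on $h$. The value is therefore $o(1)$ as $\ep\to0$, so it is zero.
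\end{proof}

\section{Solving the Monge-Ampère equation}

\subsection{Reduction to finite dimension}
By \eqref{error}, $\omega+dd^cf$ is a $\keb$ metric if it is uniformly equivalent to $\omega$ and
\[\cN(f):=\frac{(\omega+dd^cf)^n}{\omega^n}-e^{-P-\mu f}=0 .\]

\begin{prop}\label{prop LS}
For small $\ep$ there are $f\perp\cE$ and $\tau\in\cE$ with $\cN(f)=\tau$ and $\|f\|_{2,\delta}=O(F(\ep))$. For fixed $\beta$ they depend smoothly on $(h,\ep)$. Moreover
\begin{gather}
\sup\big(|f|+\sigma^{1/2}|df|_\omega+|dd^cf|_\omega\big)=o(1),\label{small}\\
\cD_\beta(\phi+f)=\cD_\beta(\phi)+o(F(\ep)),\label{energy}\\
d\cD_{\beta,\phi+f}(u)=-\langle\tau u\rangle .\label{lagrange}
\end{gather}
\end{prop}

\begin{proof}
By Lemma~\ref{lem error}, $\|\cN(0)\|_{0,\delta+1}=O(F(\ep))$. On a ball $\|f\|_{2,\delta}\le CF(\ep)$, the quantities $P$, $f$ and $dd^cf$ are $O(F(\ep)\ep^{-\delta-1})=o(1)$ for $\|\cdot\|_{0,0}$. So on this ball $\cN-\cN(0)-\cL$ is $o(1)$-Lipschitz from $\|\cdot\|_{2,\delta}$ to $\|\cdot\|_{0,\delta+1}$. Proposition~\ref{prop inv} and the contraction principle give a unique solution in the ball, and \eqref{small} holds. For fixed $\beta$, the potential $\phi$ varies smoothly in a fixed affine space over $C^{2,a}$. The implicit function theorem then gives the smooth dependence.

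The measure in \eqref{dD} at $\phi+tf$, $0\le t\le1$, has total variation at most $C\langle|\cN(tf)|\rangle$. This is $O(F(\ep))$, because $\delta+1<n$ makes $\langle\sigma^{-\delta-1}\rangle$ bounded. Together with $\sup|f|=o(1)$, this gives \eqref{energy}. Finally $\langle\tau\rangle=0$, so $\langle e^{-P-\mu f}\rangle=1$, and \eqref{dD} becomes \eqref{lagrange}.
\end{proof}

\subsection{Proof of the main theorem}
Clearly (b) implies (a). Proposition~\ref{prop nec} shows that (a) implies (c); for $n=2$, (c) always holds. Assume (c), and let $h_0$ minimize $\|\kappa\|_h$. It is unique up to $\Aut^\circ(X,D)$ by Lemma~\ref{lem KN} and Corollary~\ref{cor lift}.

\smallskip
\emph{Step 1. Choice of the parameters.}
Let $\Sigma\subset\cH$ be a small closed ball centred at $h_0$, transverse to the orbit $G_\kappa^\circ\cdot h_0$ and of complementary dimension. Then $h_0$ is the only minimizer of $\mm$ on $\Sigma$. Indeed, if $G$ fixes $\kappa$, then $\Sigma$ is a point. Otherwise $j_0=1<\alpha-1$ by Lemma~\ref{lem triv}, so $\mm=c\|\kappa\|_h^2$ and Lemma~\ref{lem KN} applies.

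Write $\ep=u\ep_\beta$ and $\mathcal F_\beta(h,u)=\cD_\beta(\phi+f)$. By Proposition~\ref{prop ding}, \eqref{energy} and \eqref{rate}, there are constants $C'(\beta)$ and $c_1>0$ such that
\[\frac{\mathcal F_\beta(h,u)-C'(\beta)}{\beta-b}\longrightarrow c_1\mm(h)\,u^\nu-\frac n{\mu_*^2}\log u\]
locally uniformly on $\Sigma\times(0,\infty)$. The limit has a unique minimizer $(h_0,u_0)$. So for $\beta$ close to $b$, the function $\mathcal F_\beta$ has an interior local minimum, which tends to $(h_0,u_0)$. We take these parameters.

\smallskip
\emph{Step 2. The obstruction vanishes.}
Write $\tau=\tau_{e'}$. We claim that
\begin{equation}\label{final}
\langle\tau_{e'}\tau_e\rangle=o(|e||e'|)\qquad\text{for all }e\in T_h\cH\times\mathbb R .
\end{equation}
Suppose first that $e$ is tangent to $\Sigma\times\mathbb R$. Criticality and \eqref{lagrange} give $\langle\tau\tau_e\rangle=-\langle\tau\,\partial_ef\rangle$. Differentiating $\langle f\tau_{e'}\rangle=0$, with $e'$ held fixed, gives
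\[-\langle\tau\,\partial_ef\rangle=\big\langle f\,(\partial_e\tau_{e'}+\tau_{e'}\Delta_\omega\partial_e\phi)\big\rangle .\]
This is $o(|e||e'|)$ by \eqref{param} and \eqref{small}.

Next, by Corollary~\ref{cor lift}, choose vector fields as in Lemma~\ref{lem futaki} which induce a basis of the tangent space to $G_\kappa^\circ\cdot h_0$. For $h$ near $h_0$, the induced vectors span a complement of $T_h\Sigma$. Let $v$ be one of these fields and $e$ the induced vector, so that $v\phi=\partial_e\phi$. Lemma~\ref{lem futaki} and \eqref{lagrange} give $\langle\tau\tau_e\rangle=-\langle\tau\,vf\rangle$. Since $v$ is tangent to $D$, we have $|v|_\omega\le C\sigma^{1/2}$, and so $vf=o(1)$ by \eqref{small}. This proves \eqref{final}.

Taking $e=e'$ and using \eqref{gram}, we get $e'=0$. So $\omega_\beta:=\omega+dd^cf$ is a $\keb$ metric, and (b) holds.

\smallskip
\emph{Step 3. Convergence.}
By \eqref{small}, $\omega_\beta=(1+o(1))\omega$. By \eqref{param}, replacing $(h,u)$ with $(h_0,u_0)$ changes $\omega$ by a factor $1+o(1)$. This proves item 1.

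Fix a small $x_0>0$. The map $\zeta\mapsto|\zeta|_h^{p-1}\zeta$ is $(1+O(\eta))$-bi-Lipschitz from $\beta^{-1}dd^c\log(1+\varrho^p)$ to $\omega_*$. By \eqref{outer}, its composition with $\Psi_\ep$ changes lengths on $\{x\ge x_0\}$ by a factor $1+o(1)$. By \eqref{inner}, the set $\{x\le x_0\}$ has diameter $O(\sqrt{x_0})$ in $X$, and the same holds for the corresponding neighbourhood of the vertex in $\overline L$. Letting $x_0\to0$ proves item 2.

On compact subsets of $M$, $\ep^{-1}\phi\to b^{-1}\Phi_{h_0}$ smoothly, and $\ep^{-1}f=O(F(\ep)\ep^{-1-\delta})\to0$ in $C^{2,a}$. Elliptic regularity for the Monge-Ampère equation gives smooth convergence. This proves item 3.\qed

\begin{proof}[Proof of Corollary~\ref{cor auto}]
By Lemma~\ref{lem triv} and section~\ref{sec setup}, $G$ fixes $\kappa$ in all the listed cases, except possibly when $n=\alpha=3$. In that case $X$ is a quadric, $D=\PP^1\times\PP^1$ and $V_1=0$. Now apply Corollary~\ref{cor lift} and the Main Theorem.
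\end{proof}

\section{Examples}\label{sec ex}

\subsection{Linear sections of homogeneous varieties}
Let $Y$ be the Grassmannian $\mathrm{Gr}(2,5)\subset\PP^9$ or the spinor tenfold in $\PP^{15}$. Let $W$ be a space of linear forms, of dimension $3$ or $2$ respectively, which cuts out a smooth complete intersection $D\subset Y$. For $0\ne e\in W^*$, let $X_e\supset D$ be cut out by $\ker e\subset W$.

The variety $X_e$ is smooth. Otherwise some hyperplane in $W$ would be tangent to $Y$. Its contact locus would be a linear space of dimension $2$ or $4$ respectively. This would meet $D$, and $D$ would be singular there.

The normal bundle $L$ of $D$ in $X_e$ is the subbundle of $N_{D/Y}=W^*\otimes\cO(1)$ spanned by $e$. So $\kappa$ is the image of $e$ under the equivariant connecting map
\begin{equation}\label{connecting}
W^*=H^0(D,N_{D/Y}(-1))\longrightarrow H^1(D,T_D(-1)).
\end{equation}
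If this map were zero, $T_D$ would be a quotient of $T_Y|_D$, and $D$ would be homogeneous. In both examples below, $D$ is not homogeneous and $W$ is an irreducible representation of a finite cover of $G$. So \eqref{connecting} is injective, and $\kappa$ has a closed orbit if and only if $e$ does.

\subsection{The quintic del Pezzo fourfold}
Take $W=\mathrm{Sym}^2\C^2\subset\Lambda^2\mathrm{Sym}^4\C^2$. Then $D$ is the quintic del Pezzo threefold. It has automorphism group $\mathrm{PGL}_2$ and is Kähler-Einstein \cite{CS}. Every $X_e$ is isomorphic to the quintic del Pezzo fourfold, and
\[n=4,\qquad\alpha=3,\qquad\beta_*=\tfrac12,\qquad j_0=1 .\]
The group $\Aut^\circ(X_e,D)$ preserves the line $\C\kappa$, and $\mathrm{PGL}_2$ does not. So the restriction map is never onto, and \cite{BG} does not apply. View $e$ as a binary quadratic form.

If $e$ has distinct roots, its orbit is closed. So $\keb$ metrics exist for $\beta$ slightly above $\frac12$, although $X_e$ itself is K-unstable \cite{Fuj}, and $\ep_\beta=(\beta-\frac12)^{1/2}$. Here $\cH$ is hyperbolic $3$-space. The Tian-Yau metrics that bubble off are those on the geodesic joining the two roots of $e$.

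If $e$ has a double root, its orbit is not closed. There is no $\keb$ metric for any $\beta\in(0,1)$. By Corollary~\ref{cor auto}, both the dimension and the value of $\alpha$ are minimal for such a pair.

\subsection{A hyperplane section of the spinor tenfold}
For a general pencil $W$, the eightfold $D$ is Pasquier's two-orbit variety for $G_2\times\mathrm{SL}_2$, and $W$ is the standard representation of $\mathrm{SL}_2$ \cite[\S4.2]{BFM}. This variety is Kähler-Einstein \cite{Kan,Del20}. No nonzero $e$ has a closed orbit. So a \emph{general} hyperplane section $D$ of the ninefold $X_e$ is Kähler-Einstein, and yet the pair carries no $\keb$ metric.

\end{document}
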